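# Scars that survive the semiclassical limit in a chaotic billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically the scars of an unstable periodic orbit in a billiard bounded by two elliptic arcs and six straight segments. We prove that the billiard is hyperbolic and ergodic. For generic values of its three shape parameters, there are infinite sequences of exact eigenstates whose scar intensity stays above a bound independent of $\hbar$. These states obey a semiclassical quantization rule to a vanishing fraction of the mean level spacing. The bound can be made arbitrarily large, and along one sequence the entire probability concentrates on the orbit.

PACS numbers: 05.45.Mt, 03.65.Ge, 03.65.Sq

Whether a scar can outlive the semiclassical limit has been debated since Heller [1] saw that eigenstates of the stadium are enhanced along unstable periodic orbits. The theories of Bogomolny [2] and Berry [3] give an excess intensity of order $\sqrt\hbar$. Robnik [4] argued that long orbits near the homoclinic manifolds of a short one can make it independent of $\hbar$, and B. Li [5] supported this numerically in the stadium, up to the millionth state. On the rigorous side, ergodicity forces almost all eigenstates to become uniform [6]. Hassell [7] showed that almost every stadium has exceptional states, and Z. Li and Zworski [8] recently obtained states concentrated on the bouncing ball orbits of stretched stadia. Those orbits are neutral. Concentration on unstable orbits is known for integrable systems [9], for cat maps with weight $1/2$ [10], and for approximate eigenfunctions [11]. On Anosov manifolds complete concentration is impossible [12].

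These results leave the question open for billiards. A computation covers a finite range of energy, and to our knowledge no ergodic billiard has been shown to have exact eigenstates that keep a positive weight on an unstable orbit (see [13] for the problem). In this paper we construct such billiards, with finitely many analytic walls, and show that the weight can equal one.

The table is an ellipse crossed by a rectangle,

$$\Omega=\{x^2+y^2/b^2<1\}\cup\{|x|<w,\ |y|<H\},\qquad \tfrac15<b<\tfrac14,\quad c-\varepsilon_0<w<c,\quad 2<H<3. \tag{1}$$

Here $(\pm c,0)$ are the foci, $c=\sqrt{1-b^2}$, and $\varepsilon_0$ is a small constant. The table is related to mushrooms and truncated ellipses [14]. Put $h=b\sqrt{1-w^2}$. The *core* $K$ is the part of the ellipse with $|y|<h$. It is bounded by two elliptic *caps* and two horizontal *mouths*, which meet at the *junctions* $(\pm w,\pm h)$. Each mouth opens into a rectangular *stem* with two side walls and one end wall. Our orbit $\gamma$ is the major axis. It is isolated and unstable, with multiplier $[(1+c)/(1-c)]^2$.

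We consider real normalized Dirichlet eigenfunctions, $-\Delta\psi=E\psi$ with $E=k^2$, so that $1/k$ plays the role of $\hbar$. For each large odd $n$ we shall find a family of orbits of period $n$ and length $\ell_n$ that spend most of their time near $\gamma$. Its semiclassical criterion is

$$E_{n,m}=\left(\frac{2\pi m-n\pi/2}{\ell_n}\right)^2-\frac{2\nu_n}{\ell_n},\qquad m=1,2,\dots, \tag{2}$$

where $\nu_n$ is defined below and does not depend on $m$. As in [5], we measure a scar by the excess intensity in the tube $\Omega_D=\Omega\cap\{|y|<D/2\}$, maximized over the width:

$$I(D)=\frac{|\Omega|}{|\Omega_D|}\int_{\Omega_D}\psi^2-1,\qquad I_{\max}=\sup_D I(D). \tag{3}$$

**Theorem.** *There are positive constants $\varepsilon_0,c_0,n_0$ with the following properties.*

*(a) Every billiard (1) is ergodic and has a positive Lyapunov exponent almost everywhere.*

*(b) For a dense $G_\delta$ set of parameters $(b,w,H)$ and every odd $n\ge n_0$, there are eigenstates, indexed by an infinite sequence of values of $m$, with*
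$$E-E_{n,m}\to0,\qquad I_{\max}\ge c_0\sqrt n-1 .$$

*(c) For the same parameters there is a sequence of eigenstates with $k\to\infty$ such that, for every continuous $f$,*
$$\int_\Omega f\psi^2\to\frac12\int_{-1}^1f(x,0)\,dx,\qquad \frac{\|\partial_y\psi\|}{k}\to0 .$$
*Its semiclassical measure is thus the invariant measure on $\gamma$, and $I_{\max}\to\infty$.*

The mean spacing of the levels $E$ is the constant $4\pi/|\Omega|$, so (b) locates the scarred states to a vanishing fraction of it.

We begin with the classical motion. Describe an oriented line by its direction $\alpha$ and its angular momentum $p$ about the origin. The billiard map $B$ of the full ellipse preserves $d\alpha\wedge dp$ and $G=p^2-c^2\sin^2\alpha$ [15]. A line with $G>0$ touches a confocal ellipse at an interior point of its chord. A line with $G<0$ passes between the foci and touches a confocal hyperbola. The lines with $G=0$ pass through a focus and form the separatrix of $\gamma$.

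As a Hamiltonian, $G$ is that of a pendulum. Let $\Phi^t$ be its flow and $\iota$ the rotation of the plane by $\pi$. The map $\iota B$ commutes with $\Phi^t$ and preserves each branch of the separatrix. Hence, for small $|G|$ (with $p>0$ if $G>0$),

$$\iota B=\Phi^{\sigma(G)},\qquad \sigma\ \text{smooth},\quad\sigma(0)\ne0. \tag{4}$$

Indeed, the implicit function theorem defines $\sigma$ near a regular point of the separatrix, and commutation spreads the identity along the level curves.

We use the cone method of Wojtkowski and Donnay [16]. Let $J$ be the transverse displacement of a neighbouring ray and $J'$ its derivative along the path. We ignore the overall sign of $(J,J')$. At a cap, let $d$ be the radius of curvature times the cosine of the angle of incidence. The radius is $(1-c^2x^2)^{3/2}/b$, so $d<1/4$ for small $\varepsilon_0$. Mark a point at distance $u$ before the reflection and its conjugate point at distance $v$ after it, so that $1/u+1/v=2/d$. A path of length $g$ with only flat reflections, and the passage between two such markers, act respectively by

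$$U(g)=\begin{pmatrix}1&g\\0&1\end{pmatrix},\qquad \begin{pmatrix}v/u&0\\2/d&u/v\end{pmatrix}. \tag{5}$$

Call a junction or a point of an end wall a *station*, and call a maximal series of cap collisions a *run*. A ray that enters a stem must hit the end wall before it returns. So at most one run lies between successive stations.

**Lemma 1.** *If $\varepsilon_0$ is small, the matrix that carries $(J,J')$ from one station to the next has nonnegative entries and a positive second column. If both stations are on end walls and a run lies between them, all entries exceed a constant $c_1>0$.*

*Proof.* Without a run the matrix is $U(g)$. Otherwise it is $U(g_2)\mathcal R\,U(g_1)$, where $\mathcal R$ leads from a marker on the entering line to a marker on the leaving line. We fix a small $G_0>0$ in case (iii), and then take $2\varepsilon_0<G_0$. In every case $g_i>0$, and $g_i>1$ when it is measured from an end wall.

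(i) Let $G>0$. Put the markers at the points of tangency with the caustic. By (5),

$$\mathcal R=\begin{pmatrix}\mu&0\\ \tau&1/\mu\end{pmatrix}. \tag{6}$$

At a point of tangency the conserved variation of $G$ equals $\pm2pJ$. Each factor $v/u$ is therefore the ratio of the values of $p$ before and after the reflection. All chords have $|p|\le1$, and $|p|$ is bounded below on lines with $G\ge0$ that meet a closed mouth. So $\mu^{\pm1}$ is bounded and $\tau$ has a positive lower bound.

(ii) Let $G\le-G_0$. Take $u=v=d$. A chord with $G<0$ that joins a cap to itself crosses the axis within $\varepsilon_0$ of a focus, so it has $G>-2\varepsilon_0$. Hence all chords of the run go from one cap to the other, and successive markers are separated by positive gaps. The matrix $\mathcal R$ is a product of matrices (5). It is nonnegative, with diagonal entries at least $1$ and lower left entry at least $8$.

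(iii) Let $-G_0<G\le0$. A line with $G=0$ that enters through a closed mouth passes a focus and hits a cap at $|x|\ge c$. Its later collisions have $|x|>c$ and converge to $\gamma$. So no finite run has $G=0$. By compactness, the number $N$ of collisions is as large as we please when $G_0$ is small, uniformly in $w\le c$ near $c$.

On lines away from $\gamma$ use the coordinates $(t,G)$, where $t$ is the flow time from the nearest vertical line. The period of the flow is $\Pi=(2/c)\mathbf K(1+G/c^2)$, with $\mathbf K$ the complete elliptic integral. Thus $\Pi\asymp\log(1/|G|)$ and $\Pi'\asymp1/|G|$. By (4) the run acts as

$$t\mapsto t+N\sigma(G)-j\,\Pi(G)/2 . \tag{7}$$

Since $t$ is bounded at both ends, the integer $j$ is nonzero and $N\le C|j|\Pi$. The $G$ derivative of (7) therefore has size $|j|/|G|$.

Put the markers at the points of tangency, which lie near foci. Then $\mathcal R$ has the form (6), with $\mu^{\pm1}$ bounded and $|\tau|\asymp|j|/|G|$. We need not know the sign of $\tau$. Since $g_1,g_2>h/2$, for small $G_0$ the terms containing $\tau$ dominate all four entries of $U(g_2)\mathcal RU(g_1)$. These entries are then large and have a common sign. ∎

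By Lemma 1 the cone $Q=JJ'\ge0$ on the end walls is invariant, and $Q$ never decreases. For a vector in the cone, one run gives

$$Q_{\rm after}\ge(1+2c_1^2)\,Q,\qquad Q_{\rm after}\ge c_1^2\,(J^2+J'^2). \tag{8}$$

Call a forward orbit *good* if it avoids the corners and completes infinitely many runs. An orbit that avoids the corners can fail to be good in three ways.

1. It stays in the core with $G=0$.
2. It stays in the core with $G\neq0$. It is then periodic, because an orbit with irrational rotation number is dense on its invariant curve and reaches a removed arc. This occurs for countably many $G$.
3. It never meets a cap again. It is then a periodic orbit of the rectangle. Unless it is vertical, its unfolded height advances between side walls by a fixed fraction of $4H$. To miss the gaps $|y|<h$, this fraction must be rational with bounded denominator. So only a discrete set of slopes occurs.

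Almost every orbit is therefore good, and the Lyapunov exponent is positive by Wojtkowski's criterion [16].

For ergodicity we use the local ergodic theorem of Del Magno and Markarian [17]. It concerns an area preserving map $\mathcal F$ with singularities on a compact surface with corners, subject to the Katok–Strelcyn derivative bounds. A point is *sufficient* if a regular piece of its orbit joins two open sets that carry a continuous invariant cone field, and multiplies $\sqrt Q$ by more than $3$. Let $S^-$ be the singular curves of $\mathcal F^{-1}$. The theorem says that a sufficient point has a neighbourhood contained, up to a null set, in one ergodic component, provided the following conditions and their time reverses hold.

- (L1) The singular set of each iterate is a finite union of compact $C^2$ arcs.
- (L2) In the two open sets, the singular curves of the backward iterates lie in the cones.
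- (L3) For almost every point of $S^-$ and every $A$, some neighbourhood carries a continuous cone field, jointly invariant with the given one, on which $\sqrt{Q(D\mathcal F^Nv)}>A\|v\|$ for some $N$.
- (L4) Vectors tangent to the unstable manifolds through the open set grow by at most a fixed factor when mapped back into a fixed neighbourhood of $S^-$.

Let $\mathcal F$ be the billiard map of $\Omega$, and take both open sets on the end walls. As coordinates we use arc length and reflection angle on the caps, and $(\alpha,p)$ on the flat walls. The norm is then comparable to $|J'_{\rm in}|+|J'_{\rm out}|$ on a cap and to $|J|+|J'|$ on a flat wall. The map is semialgebraic, so the derivative bounds follow from the Łojasiewicz inequality.

The singular curves of the backward iterates are pencils of rays issued from corners and then reflected. Lemma 1 gives (L2). For each iterate these curves form finitely many arcs, by semialgebraicity. Each arc continues analytically past its ends, with one case needing comment: the limiting ray may arrive at a junction tangentially to the cap. A pencil issued from that junction is smooth in the cap coordinates. Any other pencil has $J\ne0$ there by Lemma 1. It then crosses the curve of tangent lines transversally and again lifts to a smooth arc. The remaining collisions stay on the cap, where $B$ is smooth up to grazing. This proves (L1).

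Along a pencil from a corner, $J$ and $J'$ are nonzero at every later station, and $J\ne0$ at the focus on any entering line with $G=0$. So only countably many of its rays hit a corner, enter a run with $G=0$, or acquire one of the exceptional slopes. All other rays are good. Near such a ray, pull back the cone from the next end wall. Then (8) gives (L3).

For (L4), note that unstable vectors lie in the cones [17]. Between end wall collisions their norm drops by at most a fixed factor, by (8) if a run intervenes and by the form of $U(g)$ otherwise. It remains to bound the norm at a collision near $S^-$ by the norm at the next end wall.

- In case (i), $|pJ|$ is constant and $|J'/p|$ is nondecreasing at the markers. So $|J'|$ never exceeds a constant times its exit value.
- In case (ii), $|J|$ and $|J'|$ are nondecreasing at the markers.
- In case (iii), $|J|\ge|J'|$ at the entry marker, so the exit value of $|J'|$ is comparable to $|\tau J|$. Lines near $S^-$ stay away from $\gamma$. For them, (7) applied to the initial part of the run bounds $|J'|$ by $C|\tau J|$.

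At side walls the beam is diverging, so $|J|$ and $|J'|$ increase up to the next marker or end wall. This proves (L4). The reversed conditions follow by time reversal.

Now consider the rays that leave one end wall towards the right, or towards the left. Such a point is sufficient if its future or its past is good. An insufficient point is therefore of one of two kinds.

- Its future and its past each lead to a corner or to the separatrix. It then lies on one of countably many curves with $Q>0$ and on one of countably many curves with $Q<0$. These points are countable.
- It is periodic in the rectangle. These points lie on a discrete family of lines of constant angle. Each such line contains an interval of points whose orbits meet a cap, because the trajectories of a given slope through an end wall, taken in both time directions, fill the rectangle.

The sufficient points in each of these four half sections thus form a connected set, which lies in one ergodic component. Steep rays that cross the table with no side reflection, or with one, join the four sets. Almost every orbit visits an end wall, so (a) is proved.

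Our next step is to find the orbits that carry the scar. For $0<G<b^2$ the ellipse has a Poncelet coordinate $t\in\mathbb R/\mathbb Z$ [15], with $t=0$ at $(1,0)$. The reflections in the axes are $t\mapsto-t$ and $t\mapsto\frac12-t$, and the billiard map is $t\mapsto t+\rho(G)$. Here $\rho'<0$, and $\rho\to\frac12$ as $G\to0$. For odd $n$ choose $G_n$ with $\rho=(n-1)/2n$. The corresponding orbits have period $n$ and a common length $\ell_n$, which is smooth in $b$. We take $n_0$ so large that $\sqrt{G_n}<h$.

Modulo $\frac12$, the caps occupy $|t|<t_c$ with $t_c<\frac14$. The vertical tangent $x=\sqrt{c^2+G_n}>w$ to the caustic has its ends $t=\pm\rho/2$ inside a cap, so $\rho<2t_c$. The removed interval therefore has length $\frac12-2t_c<\frac1{2n}$. The $n$ collision points, taken modulo $\frac12$, are equally spaced by $\frac1{2n}$. Hence there is a maximal open interval $\Theta$ of starting points whose orbits hit only the caps. At each end of $\Theta$ exactly one collision crosses a junction.

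These orbits are almost horizontal. By (4), their directions $\alpha_j$ modulo $\pi$ are spaced by the flow time $|\sigma(G_n)|\asymp1$ over one half turn. The element of flow time is $d\alpha/2p\le d\alpha/(2c|\sin\alpha|)$, so $\sum_j\sin^2\alpha_j\le C$. Most chords are thus close to $\gamma$, and $\ell_n\asymp n$. The first variation of length under a vertical stretch gives

$$\vartheta_n=\frac{b\,\partial_b\ell_n}{\ell_n}=\frac1{\ell_n}\sum_j(\text{length of chord }j)\sin^2\alpha_j\le\frac{C_1}{n}. \tag{9}$$

We now quantize one family, in the manner of Keller and Rubinow [18]. Constants may depend on $n$ until the end of the proof of Lemma 2. For $t$ near $\Theta$, let $z_j(t)$ be the collision points in the full ellipse and $\omega_j=(\cos\alpha_j,\sin\alpha_j)$ the direction from $z_j$ to $z_{j+1}$. Let $v_j$ and $u_j$ be the distances from the point of tangency to these two ends. Define $S_0'=\omega_0\cdot z_0'$ and $S_{j+1}=S_j+|z_{j+1}-z_j|$. Then $S_j'=\omega_j\cdot z_j'$ and $S_n=S_0+\ell_n$. The beam

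$$W_j[g](z)=\sqrt{\frac k{2\pi}}\int g(t)\sqrt{\alpha_j'}\;e^{ik[S_j+\omega_j\cdot(z-z_j)]}\,dt \tag{10}$$

solves $(\Delta+k^2)W=0$ exactly. Its phase is stationary when $z$ lies on the chord $t$. The second derivative of the phase is $\alpha_j'^2v_j$ at $z_j$ and $-\alpha_j'^2u_j$ at $z_{j+1}$. Hence

$$W_j[g](z_j)=\frac{e^{ikS_j+i\pi/4}}{\sqrt{\alpha_j'v_j}}\Big[g+\frac{i\,g''}{2k\alpha_j'^2v_j}+\dots\Big],\qquad W_j[g](z_{j+1})=\frac{e^{ikS_{j+1}-i\pi/4}}{\sqrt{\alpha_j'u_j}}\Big[g-\frac{i\,g''}{2k\alpha_j'^2u_j}+\dots\Big],$$

where we display only the highest derivative in the $1/k$ term. The law of reflection gives $\alpha_j'u_j=\alpha_{j+1}'v_{j+1}$. Two consecutive beams therefore cancel on the ellipse to all orders if $g_{j+1}=T_jg_j$. Here $T_j=i(1+\dots)$ is a series whose $k^{-s}$ coefficient is a differential operator of order at most $2s$. One round trip gives

$$T=i^ne^{ik\ell_n}\Big(1+\frac{iP}{k}+\dots\Big),\qquad P=-\beta(t)\,\partial_t^2+\text{lower order terms},\quad\beta>0. \tag{11}$$

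The operator $P$ is symmetric in $L^2(dt)$. To see this, take a fixed compactly supported $g_0$ and $k$ with $i^ne^{ik\ell_n}=1$, and let $q=\sum_jW_j[g_j]$. On the ellipse $q$ is negligible except near $z_0$. The displayed expansions give $\oint\bar q\,\partial_\nu q=2\int\overline{Pg_0}\,g_0\,dt+O(1/k)$, where $\nu$ is the outward normal. The left side is real by Green's formula.

We define $\nu_n$ in (2) as the lowest Dirichlet eigenvalue of $P$ on $\Theta$. It is simple, and hence smooth in $(b,w)$. The choice of an amplitude that vanishes at the edges is familiar from open resonators [18].

**Lemma 2.** *Fix an odd $n\ge n_0$ and $\varepsilon>0$. The measure of the set of parameters for which no eigenvalue lies within $\varepsilon$ of $E_{n,m}$ tends to zero as $m\to\infty$.*

*Proof.* Put $E=k^2=E_{n,m}$. The stems have transverse modes $e_l=w^{-1/2}\sin\xi_l(x+w)$ with $\xi_l=\pi l/2w$. Put $\kappa_l=\sqrt{k^2-\xi_l^2}$. Outside a set of $w$ of measure $O(k^{-1/2})$, every $|\kappa_l|$ is at least $k^{1/4}$, and we assume this. By dominated convergence it suffices to fix $(b,w)$ and vary the stem length $L=H-h$.

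Let $g$ be the eigenfunction belonging to $\nu_n$, continued slightly beyond $\Theta$ as a solution of its differential equation. By (2) and (11), $(T-1)g=O(k^{-2})$. Put $\delta=k^{-2/5}$. Let $\chi$ equal $1$ within $\delta$ of $\Theta$ and $0$ beyond $2\delta$, with $\chi^{(s)}=O(\delta^{-s})$. On such amplitudes each successive term of the series gains $(k\delta^2)^{-1}=k^{-1/5}$, and we truncate at a high order.

Start with $g_0=\chi g$ and transport it around the orbit. The mismatch is $(T-1)g_0=O(k^{-2})+d_-+d_+$. The terms $d_\pm$ are supported in the two transition zones of $\chi$, and their derivatives of order $s$ are $O(\delta^{1-s})$. Add $d_+$ to $g_0$ and transport the addition only as far as the collision that crosses a junction at that end of $\Theta$. Do the same with $d_-$. These two mismatches now lie on removed arcs, where no boundary condition is required.

The sum $q$ of the $n$ beams is an exact Helmholtz solution. On the caps it is $O(k^{-2})$, each derivative costing at most a factor $k$. The beams have disjoint sets of directions, so $\|q\|_{L^2(K)}$ is bounded below.

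On the mouths $q$ is negligible except within $O(\delta)$ of a junction. There it is a sum of waves $Ae^{ik\varphi}$ with $|\nabla\varphi|=1$. No chord runs along a mouth, since $\sqrt{G_n}<h$, so $|\partial_x\varphi|\le1-2\eta_0$ for some $\eta_0>0$. Because $g$ vanishes at the ends of $\Theta$, at distance $r$ from the junction we have

$$|\partial^sA|\le C_s\,r^{1-s},\qquad 1/k\le r\le C\delta. \tag{12}$$

Fix a smooth $\zeta$ equal to $1$ on $[0,1]$ and $0$ beyond $2$, and a large constant $R$. Subtract from $q$ its values on the caps, extended inwards with the factor $\zeta(k\cdot\text{distance})$. Then multiply by $1-\zeta(kr/R)$ at each junction. The result $q_1$ vanishes on the caps, and in $K$

$$(\Delta+E)q_1=F_1+O_{L^2}(k^{-1/2}).$$

The term $F_1$ is supported within $2R/k$ of the junctions, and $\|F_1\|\le CR$ by (12).

Let $s=|y|-h$. Let $f_l$ and $f_l'$ be the mode coefficients of $q_1$ and $\partial_sq_1$ on the mouths, with $l$ running over both stems. For the *high* modes, $\xi_l>(1-\eta_0)k$, four integrations by parts and (12) give $|f_l|+|f_l'|/k\le Ck^2R^{-2}\xi_l^{-4}$. Extend these data into the stems by

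$$V_0=\sum_{\rm high}(f_l+sf_l')\,\zeta(\xi_ls)\,e_l,\qquad \|(\Delta+E)V_0\|^2\le C\sum_{\rm high}\big(\xi_l^3|f_l|^2+\xi_l|f_l'|^2\big)\le CR^{-4}.$$

Extend the remaining, *low*, modes as free waves $\kappa_l^{-1/2}(a_l^-e^{-i\kappa_ls}+a_l^+e^{i\kappa_ls})$. Set $a_l^\pm=0$ for the other propagating modes. By (12),

$$\|a^-\|^2+\|a^+\|^2\le Ck\delta^3=Ck^{-1/5}. \tag{13}$$

We still have to meet the condition on the end walls. We do so with an absorbing term and harmonic measure, an idea used with a stretching parameter in [8]. Given incoming amplitudes $a$, solve $(\Delta+E+i)u=0$ in $K$, with $u=0$ on the caps. On the mouths require

$$\partial_su_l-i\kappa_lu_l=-2i\sqrt{\kappa_l}\,a_l\quad(\xi_l<k),\qquad \partial_su_l=-|\kappa_l|u_l\quad(\xi_l>k).$$

The associated form has imaginary part at most $-\|u\|^2$, so the Fredholm alternative gives a unique solution. Let $Sa$ be its outgoing amplitudes. The matrix $S$ does not depend on $L$. Green's formula gives

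$$\|a\|^2-\|Sa\|^2=\|u\|_{L^2(K)}^2,$$

and in particular $\|S\|<1$. Continue $u$ into the stems by free and decaying waves. With $Z=\mathrm{diag}(e^{2i\kappa_lL})$, the total propagating field vanishes at $s=L$ if

$$a=-(1+ZS)^{-1}a^--Z(1+SZ)^{-1}a^+ .$$

Treating the two terms separately, we obtain

$$\|u\|_{L^2(K)}^2\le2\,\mathrm{Re}\Big\langle\frac{1-ZS}{1+ZS}\,a^-,a^-\Big\rangle+2\,\mathrm{Re}\Big\langle\frac{1-SZ}{1+SZ}\,a^+,a^+\Big\rangle. \tag{14}$$

The right side is a bounded nonnegative harmonic function of $L$ in the upper half plane. At $L=2+i$ we have $\|Z\|\le\frac12$, so its value there is $O(k^{-1/5})$ by (13). The Poisson formula gives $\int_1^3\|u\|_{L^2(K)}^2\,dL=O(k^{-1/5})$. Hence $\|u\|_{L^2(K)}\le k^{-1/20}$ outside a set of $L$ of vanishing measure.

For such $L$, add $u$ to the extended $q_1$ and cut off the evanescent modes between $s=\frac12$ and $s=1$. These modes are pure exponentials for $s\ge\frac14$, so the cutoff error is negligible relative to the norm of the sum. We obtain $\Psi$ in the domain of the Dirichlet Laplacian of $\Omega$, with

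$$(\Delta+E)\Psi=F_1+F_2,\qquad\|F_2\|\le(CR^{-2}+o(1))\|\Psi\|,\qquad\|\Psi\|\ge1/C .$$

Choose $R$ with $CR^{-2}<\varepsilon/2$. Suppose that, along a sequence of such $m$ and $L$, no eigenvalue lies within $\varepsilon$ of $E$. Then $\phi=(\Delta+E)^{-2}F_1$ and $(\Delta+E)\phi$ are bounded in $L^2$. Magnify $\phi$ by the factor $k$ about a junction, preserving the $L^2$ norm. The magnified functions are bounded in $H^1$. Any weak limit is a square integrable Dirichlet solution of $(\Delta+1)\phi_\infty=0$ in an infinite sector. It must vanish, since otherwise dilations would make every positive number an eigenvalue.

By Rellich compactness, the mass of $\phi$ on the support of $F_1$ tends to zero. Thus $\|(\Delta+E)^{-1}F_1\|^2=\langle F_1,\phi\rangle\to0$. It follows that $\|\Psi\|\le(\frac12+o(1))\|\Psi\|+o(1)$, a contradiction. ∎

Lemma 2 supplies eigenvalues. To show that some of the eigenfunctions are scarred, we compare the speeds of the levels, adapting Hassell's argument [7,8]. Deform the table along the path $(be^\lambda,\,w+\lambda,\,He^\lambda)$. This deformation is generated by a smooth vector field. All interior angles are less than $2\pi$, so eigenfunctions lie in $H^s$ for some $s>\frac32$ [19]. The Hadamard formula therefore applies, and a level moves with velocity $-V(\psi)$, where

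$$V(\psi)=\oint\varrho\,|\partial_\nu\psi|^2,\qquad\varrho=y\nu_y+\mathbf 1_{\rm side\ walls}\ge0 . \tag{15}$$

The Rellich identity also holds for every smooth vector field $X$:

$$\oint(X\cdot\nu)|\partial_\nu\psi|^2=\int_\Omega\Big[2\nabla\psi\cdot(DX)\nabla\psi-(\mathrm{div}X)\big(|\nabla\psi|^2-E\psi^2\big)\Big]. \tag{16}$$

By (2) and (9), $dE_{n,m}/d\lambda=-2\vartheta_nE_{n,m}+O(1)$.

Let $\mathcal U_{n,M}$ be the set of parameters with the following property. For some $m>M$ there is an eigenvalue $E$ with $|E-E_{n,m}|<1/M$ for which the mean of $V$ over an orthonormal basis of the eigenspace is less than $4C_1E/n$. This set is open. Indeed, by (16) the trace of $V$ over a cluster of eigenvalues is continuous in the parameters, and when the cluster splits, one part has mean at most that of the whole.

The set is also dense. Suppose that it misses a small box made of paths of length $\lambda_0$. Take $2\varepsilon<1/M$. Let $\Xi$ be a smooth nonincreasing function, equal to $1$ below $-2\varepsilon$ and $0$ above $2\varepsilon$, with $|\Xi'|\ge1/(8\varepsilon)$ on $[-\varepsilon,\varepsilon]$. The count $\mathcal N=\sum_j\Xi(E_j-E_{n,m})$ lies between $0$ and $CE_{n,m}$ by Weyl's bound, with $C$ independent of $\varepsilon$. For large $m$ our assumption gives

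$$\frac{d\mathcal N}{d\lambda}=\sum_j|\Xi'|\,\big[V(\psi_j)-2\vartheta_nE_{n,m}+O(1)\big]\ \ge\ \frac{C_1}{n}\,E_{n,m}\sum_j|\Xi'| .$$

By Lemma 2 and Fubini's theorem, for large $m$ some path in the box has an eigenvalue within $\varepsilon$ of $E_{n,m}$ over at least half of its length. Integration gives $C_1\lambda_0/(16n\varepsilon)\le C$, which is false for small $\varepsilon$.

By Baire's theorem the intersection of all the sets $\mathcal U_{n,M}$ is a dense $G_\delta$. For parameters in it and each odd $n\ge n_0$, there is an infinite sequence of eigenstates with

$$E-E_{n,m}\to0,\qquad V(\psi)\le\eta E,\qquad\eta=4C_1/n. \tag{17}$$

It remains to convert (17) into intensity. Taking $X=(0,y)$ in (16) gives $2\|\psi_y\|^2\le V\le\eta E$. Next take $X=(x\chi(y),0)$, where now $\chi=0$ for $|y|<y_0/2$, $\chi=1$ for $|y|>y_0$, and $|\chi'|\le C/y_0$. Then

$$\int\chi\,(\psi_x^2-\psi_y^2+E\psi^2)+2\int x\chi'\psi_x\psi_y=\oint\chi\,x\nu_x|\partial_\nu\psi|^2 .$$

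On the boundary $\chi\,x\nu_x\le C\varrho/y_0^2$ for $y_0\le1$. Hence

$$\int_{|y|>y_0}\psi^2\le C\left(\frac{\eta}{y_0^2}+\frac{\sqrt\eta}{y_0}\right), \tag{18}$$

with $C$ independent of $n$ and $k$. A tube of width $C'\sqrt\eta$ therefore holds half of the probability. By (3), $I_{\max}\ge c_0\sqrt n-1$, which proves (b).

For (c), choose one state from each sequence (17), with $n\to\infty$ and $k\to\infty$. Then $\|\psi_y\|/k\to0$, and by (18) all the probability approaches $y=0$. Take $X=(F(x),0)$ with $F$ smooth and $F(\pm1)=0$. On the caps $|F|\le Cy^2$, so $|F\nu_x|\le C\varrho$ on the whole boundary. Thus (16) gives $\int F'(\psi_x^2+E\psi^2)=o(E)$. Integration by parts gives $\int F'|\nabla\psi|^2=E\int F'\psi^2+O(k)$. Together these show that $\int F'\psi^2\to0$.

Every smooth function of mean zero on $[-1,1]$ is such an $F'$, so the limiting distribution on the axis is uniform. The momentum is horizontal, and its two signs have equal weight because $\psi$ is real. This completes the proof of the theorem.

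In this paper we have shown that a scar intensity which does not decay with $\hbar$, observed numerically in [5], occurs rigorously in a hyperbolic and ergodic billiard, and that an unstable orbit can even carry the whole state. The scar is supported by long periodic orbits that accumulate on the homoclinic manifold of the short one, in the spirit of Robnik's proposal [4]. There is no conflict with quantum ergodicity [6], which permits sparse exceptional sequences, or with [12], since the flow is not Anosov. The theorem gives generic parameters rather than explicit ones, and it does not locate the maximum of $I(D)$ at one or two wavelengths. It also does not decide the case of the diamond orbit in the stadium itself.

**References**

[1] E. J. Heller, Phys. Rev. Lett. **53**, 1515 (1984).

[2] E. B. Bogomolny, Physica D **31**, 169 (1988).

[3] M. V. Berry, Proc. R. Soc. London A **423**, 219 (1989).

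[4] M. Robnik, preprint (1989), as described in [5].

[5] B. Li, *Numerical study of scars in a chaotic billiard*, arXiv:chao-dyn/9705007.

[6] A. I. Shnirelman, Usp. Mat. Nauk **29**(6), 181 (1974); S. Zelditch and M. Zworski, Commun. Math. Phys. **175**, 673 (1996).

[7] A. Hassell, Ann. Math. **171**, 605 (2010).

[8] Z. Li and M. Zworski, *Bouncing-ball modes in ergodic billiards*, arXiv:2609.36501.

[9] Y. Colin de Verdière and B. Parisse, Commun. Partial Differ. Equations **19**, 1535 (1994).

[10] F. Faure, S. Nonnenmacher, and S. De Bièvre, Commun. Math. Phys. **239**, 449 (2003).

[11] S. Eswarathasan and S. Nonnenmacher, Ann. Inst. Fourier **67**, 2307 (2017).

[12] N. Anantharaman, Ann. Math. **168**, 435 (2008).

[13] S. Zelditch, *Recent developments in mathematical quantum chaos*, arXiv:0911.4312; N. Burq and M. Zworski, SIAM Rev. **47**, 43 (2005).

[14] L. A. Bunimovich, Chaos **11**, 802 (2001); G. Del Magno, Nonlinearity **14**, 1761 (2001).

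[15] S. Tabachnikov, *Geometry and Billiards* (AMS, 2005); S.-J. Chang and R. Friedberg, J. Math. Phys. **29**, 1537 (1988).

[16] M. Wojtkowski, Commun. Math. Phys. **105**, 391 (1986); V. J. Donnay, Commun. Math. Phys. **141**, 225 (1991).

[17] G. Del Magno and R. Markarian, Ergod. Theory Dyn. Syst. **33**, 983 (2013), Theorem 4.1; arXiv:1010.1229.

[18] J. B. Keller and S. I. Rubinow, Ann. Phys. (N.Y.) **9**, 24 (1960); L. A. Weinstein, *Open Resonators and Open Waveguides* (Golem, 1969).

[19] P. Grisvard, *Elliptic Problems in Nonsmooth Domains* (Pitman, 1985).
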